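# Bound-state energy of the $d=3$ Ising model with extended interactions: Existence, uniqueness, and exact asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The transfer-matrix spectrum of a three-dimensional Ising model with a pair interaction of range $R$ is determined up to the two-magnon threshold. The analysis is rigorous and is carried out in infinite volume. At every temperature below the mean-field critical one, and for all sufficiently large $R$, the zero-momentum spectrum contains exactly one level $m_2$ between the elementary gap $m_1$ and the threshold $2m_1$. The mass-gap ratio is $m_2/m_1=2-\exp[-(\gamma+o(1))R^3]$, and we give $\gamma$ in closed form as a function of temperature and magnetic field. We also locate the line on which the bound state disappears. The states of three or more magnons are controlled by a finite-size recursion that cancels the one- and two-magnon contributions to a trace.

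## I. INTRODUCTION

The lowest gap $m_1$ of a transfer matrix sets the correlation length, and the next levels show how the excitations interact. In an ordered Ising magnet, two magnons are expected to attract each other and to form a state with gap $m_2<2m_1$. In $d=2$, a spectrum of bound states is known exactly for the critical field theory in a magnetic field [1].

In $d=3$, the evidence is mostly numerical. Monte Carlo simulation gave $m_2/m_1=1.83(3)$ [2]. Nishiyama diagonalized a model with extended interactions and obtained $1.84(3)$ [3], later refined to $1.84(1)$ [4]. The nonperturbative renormalization group gave $1.82(2)$ [5]. On the critical isotherm, a recent fuzzy-sphere calculation reports $1.829(2)$ at finite volume [6]; see also Ref. [7]. Each estimate involves an extrapolation or a truncation. None proves that the level exists in the infinite system, or excludes another level just below $2m_1$.

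Here we settle both questions for an Ising model whose correlation length can be arbitrarily large. The Hamiltonian, in units of the temperature, is

$$
H=-\frac\beta2\sum_{i,j\in\mathbb Z^3}J_{ij}S_iS_j-h\sum_iS_i,\qquad J=(1-R^2\Delta_1)^{-1}. \tag{1}
$$

The spins are $S_i=\pm1$, $\Delta_1$ is the lattice Laplacian, and $R$ is a positive integer. The couplings are positive, decay exponentially over $R$ sites, and satisfy $\sum_jJ_{ij}=1$. We consider the plus state, either for $h=0$, $\beta>1$, or for $h>0$, $\beta>0$. Let $M$ be the positive solution of $M=\tanh(\beta M+h)$, and set

$$
\mu=\sqrt{1-\beta(1-M^2)},\qquad Q=\beta(1-M^2)(3+M^2)-3(1-3M^2). \tag{2}
$$

Let $T$ be the infinite-volume transfer matrix, normalized to have largest eigenvalue one. By the zero-momentum spectrum we mean the section at $P=0$ of the joint spectrum of $-\ln T$ and the transverse momentum $P$.

**Theorem.** *Fix $(\beta,h)$ as above with $Q\ne0$, and let $R$ be sufficiently large. The lowest nonzero point of the zero-momentum spectrum is a nondegenerate level $m_1=(\mu+o(1))/R$, and a continuum begins at $2m_1$. If $Q<0$, there is no spectrum in $(m_1,2m_1)$. If $Q>0$, this interval contains exactly one level $m_2$, which is nondegenerate, and*

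$$
\lim_{R\to\infty}\frac1{R^3}\ln\Big(2-\frac{m_2}{m_1}\Big)=-\gamma,\qquad \gamma=\frac{48\pi\mu^3}{\beta^2(1-M^2)\,Q}. \tag{3}
$$

For $\beta\ge1$ we have $Q\ge7M^2-M^4>0$. Binding therefore occurs at every $\beta>1$, with or without a field. The theorem concerns large $R$ at fixed $(\beta,h)$. It does not add digits to the universal number near $1.83$; the two regimes are compared in Sec. III.

The closest analytical work is that of Caselle, Hasenbusch, Provero, and Zarembo [8]. They summed ladder diagrams of the broken-phase $\phi^4$ theory and predicted a relative binding energy of order $e^{-8\pi m_1/g}$ at small coupling $g$. The mechanism, in which magnon exchange outweighs the contact repulsion, is theirs. Their calculation is formal and takes the particle structure for granted. Equation (3) proves a law of this type for a spin model, and reproduces their exponent as $\beta\downarrow1$ at $h=0$.

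Rigorous results on excited levels are available at very low temperature, or equivalently in strongly coupled gauge theory [9], and for other single-spin distributions at high temperature [10]. In those regimes the correlation length is less than a lattice spacing. Bound states have also been constructed in weakly coupled $d=2$ field theories by cluster expansions [11]. We know of no earlier proof for a $d=3$ Ising model with a large correlation length.

Two of our tools are borrowed. The doubling argument for the first gap comes from the proof of the Haldane gap [12], which Grover extended to higher dimensions and nearly degenerate vacua [13]. The final rank-one analysis follows Simon's treatment of weak potentials in the plane [14]. A related study of the upper gap of the planar Ising model is Ref. [15]. Our main new step is a second doubling argument, which reaches beyond the two-magnon threshold.

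Section II contains the proof, beginning with the method. Section III summarizes the result and discusses its scope.

## II. ANALYTICAL RESULTS

Throughout, $(\beta,h)$ is fixed and $R$ is large. The positive constants $C,c$ do not depend on $R$ or on the system size. A quantity is called *negligible* if it is $O(R^{-N})$ for every $N$.

### A. Method: Kac's field representation

We measure lengths in units of $R$ sites. Integrals denote lattice sums with weight $R^{-3}$ per site, or $R^{-2}$ in a plane, and $\Delta=R^2\Delta_1$. The transfer direction is called time.

Following Kac [16], let $\phi$ be the sum of $\beta JS$ and an independent centered Gaussian field of covariance $\beta J$. Given $\phi$, the spins are independent with means $\tanh(\phi+h)$. The field has the nearest-neighbor weight $e^{-\mathcal S/\hbar}$, where

$$
\mathcal S=\int\Big[\tfrac12|\nabla\phi|^2+V(\phi)\Big],\quad V=\tfrac12\phi^2-\beta\ln\cosh(\phi+h)+\text{const},\quad \hbar=\frac\beta{R^3}. \tag{4}
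$$

We choose the constant so that $\min V=0$. The minimum is attained at $\phi_0=\beta M$, and also at $-\phi_0$ if $h=0$. We have $V''\le1$, and $V$ is at least $c$ times the squared distance to the set of minimizers. At $\phi_0$,

$$
V''=\mu^2,\qquad V'''=V_3=2\beta M(1-M^2),\qquad V''''=V_4=2\beta(1-M^2)(1-3M^2).
$$

The combination that will govern binding is

$$
A=\frac{5V_3^2}{3\mu^2}-V_4=\frac{2\beta(1-M^2)}{3\mu^2}\,Q. \tag{5}
$$

For fixed $b>0$, the Green function $D_b=(b^2-\Delta)^{-1}$ obeys the standard bounds

$$
0\le D_b(x)\le\frac{Ce^{-c|x|}}{|x|+R^{-1}},\qquad \int|\nabla D_b|\le C. \tag{6}
$$

For $h>0$ the Gibbs state is unique [17], and the plus state at $h=0$ is its limit as $h\downarrow0$. These states inherit site and bond reflection positivity from periodic boxes. Functions of $\phi$ at nonnegative times therefore generate a Hilbert space $\mathcal H$, with a vacuum $\Omega$ and a transfer matrix $0\le T\le1$. We write $U=T^R$.

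Passing to $\phi$ introduces no spurious levels. Integration by parts at the site just above a time-zero site $x$ expresses a factor $\phi(x)$, inside a vector of $\mathcal H$, through fields at positive times. Repeating this removes any polynomial in the time-zero fields. Polynomials are dense because $\phi$ has Gaussian tails. Thus $T$ has dense range and is injective.

Now let $\mathcal H_S$ be the closed subspace generated by the spins at positive times. It is invariant under $T$, and under $T\tanh(\phi(x)+h)$ for $x$ at time zero. Since $T$ is self-adjoint and injective, $\mathcal H_S$ is invariant under $\tanh(\phi(x)+h)$, and hence under all bounded functions of the time-zero field. It contains $\Omega$, so $\mathcal H_S=\mathcal H$.

We next define the finite systems. For $h>0$, let $Z(t,a,b)$ be the partition function of Eq. (4) on a periodic $t\times a\times b$ box. For $h=0$, let it be half the sum over all eight periodic or antiperiodic boundary conditions, and allow only observables even in $\phi$. In both cases $Z$ is symmetric in its arguments, and

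$$
Z(t,a,b)=\operatorname{Tr}\mathcal T_{a,b}^{\,t}
$$

for a positive trace-class operator $\mathcal T_{a,b}$. For $h=0$, this operator is the direct sum over the four transverse boundary conditions, restricted to even functions. The restriction removes the doubling of the ground state. On a finite cross-section we put $U=\mathcal T_{a,b}/\|\mathcal T_{a,b}\|$.

It remains to connect these boxes with the plus state at $h=0$. We use Raoufi's theorem [18]: for summable, irreducible, lattice-symmetric ferromagnetic couplings, every Gibbs state invariant under translations and the other lattice symmetries is a mixture of the plus and minus states. Any limit of our cubic boxes thus agrees with the plus state on even observables.

Even observables are moreover dense in $\mathcal H$. The infrared bound [19] gives $\langle(\phi(x)-\phi(y))^2\rangle\le CR^{-2}$ for all $x,y$. Equations (7) and (13) below give $\langle\phi^2\rangle\ge\phi_0^2/2$. Since the plus state is mixing, $\langle\phi\rangle\ne0$. An odd observable $O$ is then the $L^2$ limit of the even observables $O\bar\phi/\langle\phi\rangle$, where $\bar\phi$ is the average over a large time-zero square.

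### B. Finite clusters

In this subsection the sides of the box are integers between $1$ and $(\ln R)^3$, and its volume is $v$. We first show that, outside an event of negligible probability, the boundary condition is periodic and

$$
\max_x|\phi(x)-\phi_0|\le s:=R^{-0.9}, \tag{7}
$$

up to a global sign change if $h=0$.

Let $Z_b$ be the periodic partition function with potential $b^2\phi^2/2$. From $V(\phi_0+\zeta)\le\zeta^2/2$ we get $Z\ge Z_1/2$. We also have $V/2\ge\phi^2/(2R^2)-C/R^2$, and a sum over Fourier modes gives $\ln(Z_{1/R}/Z_1)\le CRv$. Antiperiodic conditions only decrease a Gaussian partition function, since they insert signs in the closed-walk expansion of its logarithm. Consequently

$$
\big\langle e^{\int V/(2\hbar)}\big\rangle\le e^{CRv}.
$$

Hence $\int V\le CR^{-2}v$, except with negligible probability.

Next, $V''\le1$ implies

$$
\mathcal S(\phi+f)\le\mathcal S(\phi)+(f,\mathcal S'(\phi))+\tfrac12(f,(1-\Delta)f).
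$$

Shifting the integration variable gives $\langle e^{-(f,\mathcal S')/\hbar}\rangle\le e^{(f,(1-\Delta)f)/(2\hbar)}$ for each boundary condition. Take $f$ proportional to the Green function of $1-\Delta$ on the box. We find that

$$
\Theta=D_1\mathcal S'=\phi-\beta D_1\tanh(\phi+h)
$$

is sub-Gaussian at each site, with variance parameter at most $C\hbar R$. Thus $\max|\Theta|\le R^{-0.95}$, except with negligible probability.

By Eq. (6), $\phi-\Theta$ has a bounded Lipschitz constant. Together with the bound on $\int V$, this places $\phi$ within $o(1)$ of a minimizer at every site. Neighboring sites must choose the same minimizer, which excludes antiperiodicity. Finally,

$$
\phi-\phi_0=\beta D_1[\tanh(\phi+h)-M]+\Theta,
$$

and $D_1$ is bounded from $L^2$ to $L^\infty$. Since $\|\phi-\phi_0\|_2\le CR^{-1}v^{1/2}$, Eq. (7) follows.

We can now compare with a Gaussian field $\zeta$ of covariance $\hbar D_\mu$. Define $V_{\rm int}(\zeta)=V(\phi_0+\zeta)-\mu^2\zeta^2/2$ on $[-s,s]$, extend it continuously by constants, and put $I=\hbar^{-1}\int V_{\rm int}(\zeta)$. The cubic term has mean zero, so the Gaussian mean of $I$ is $O(v/R)$. As a function of the underlying independent standard normal variables, $I$ has squared Lipschitz constant at most $Cs^4v/\hbar\le CR^{-0.6}v$.

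Gaussian concentration gives $\|I\|_n=O(R^{-1/4})$ and $\mathbb E e^{-nI}=1+O(R^{-1/2})$ for every fixed $n$. The event $\max|\zeta|>s$ is negligible for the Gaussian field as well. Therefore

$$
Z=Z_\mu\,[1+O(R^{-1/2})]. \tag{8}
$$

Fix a bounded continuous function $\eta$ of $\phi$ that equals $\phi-\phi_0$ near $\phi_0$ and is even if $h=0$. Up to negligible errors, its cumulants are those of $\zeta$ with the weight $e^{-I}$. Expand in $I$ by Taylor's formula; the remainder of order $n$ is $O(R^{-n/4})$. In the coefficients, replace $V_{\rm int}$ by a Taylor polynomial of high degree. For every $N$, each cumulant of $\eta$ is then a finite sum of connected Feynman graphs plus $O(R^{-N})$, uniformly in the positions.

### C. Finite-size analysis of the first gap

We pass to infinite volume by the doubling method of Refs. [12,13]. All box sides are now powers of two. Define

$$
X(t;a,b)=\operatorname{Tr}U^t-1,\qquad p(t;a,b)=2\ln Z(t,a,b)-\ln Z(2t,a,b).
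$$

The function $X(t)^{1/t}$ is nonincreasing, and $\ln(1+X)\le p\le2X$. Thus

$$
p(2t;a,b)\le8\,p(t;a,b)^2\quad\text{if }p(t;a,b)\le1. \tag{9}
$$

The symmetry of $Z$ gives

$$
p(t;2a,b)=2p(t;a,b)-2p(a;t,b)+p(a;2t,b)\le2p(t;a,b)+p(a;2t,b). \tag{10}
$$

Put $q(a,b)=p(a/2;a,b)$ for $a\ge b$. As long as $q\le1/648$, these relations yield

$$
p(a/2;2a,b)\le3q(a,b),\qquad p(a/2;2a,2a)\le9q(a,a),
$$

and hence $q(2a,b)\le648\,q(a,b)^2$ and $q(2a,2a)\le648\,q(a,a)^2$.

Set $\alpha=0.9\mu$. For fixed $\ell$ and $R\to\infty$, Eq. (8) shows that $q(\ell,\ell)$ tends to its free-field value, which is at most $C\ell^2e^{-\mu\ell/2}$. We may therefore fix $\ell$ so that $648\,q(\ell,\ell)\le e^{-\alpha\ell/2}$ for all large $R$. Induction gives $648\,q(a,b)\le e^{-\alpha a/2}$ for $a\ge b\ge\ell$. The intermediate bounds on $p$ then give

$$
X(t;a,b)\le e^{-\alpha t}\qquad\big(a,b\ge2\ell,\ \ t\ge\tfrac14\max(a,b)\big). \tag{11}
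$$

We draw three consequences. The first concerns $Y(t,L)=\ln[1+X(t;L,L)]$. For $2\ell\le t\le L$,

$$
Y(t,2L)=4Y(t,L)+O(e^{-\alpha L}),\qquad Y(t,L)\le C(L/t)^2e^{-\alpha t}. \tag{12}
$$

Indeed, for $a=L$ or $2L$,

$$
Y(t,a)=\ln Z(t,a,a)-\frac tL\ln Z(L,a,a)+O(e^{-\alpha L}),
$$

while for $t'=t$ or $L$,

$$
\ln Z(t',2L,2L)-4\ln Z(t',L,L)=-2p(L;t',L)-p(L;t',2L)=O(e^{-\alpha L}).
$$

This proves the first part of Eq. (12). Iteration from $L=t$ proves the second.

The second consequence concerns a bounded observable $O$ supported in a cube of side $L/2$. In the trace formula for $\langle O\rangle$, the slab containing $O$ is an operator of norm at most $\|O\|_\infty$. By Eq. (11), the rest of the trace may be replaced by the vacuum projection. Changing one side of the box from $L$ to $2L$ or to $\infty$ therefore changes $\langle O\rangle$ by $O(e^{-cL})\|O\|_\infty$. Doubling the sides in turn, we get

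$$
|\langle O\rangle_L-\langle O\rangle|\le C\|O\|_\infty e^{-cL}. \tag{13}
$$

Here $\langle\cdot\rangle_L$ refers either to the cubic box or to the infinitely long cylinder of cross-section $L\times L$.

The third consequence is clustering. For $n\le4$ points of diameter $\delta$,

$$
|\langle\eta(x_1);\dots;\eta(x_n)\rangle_L|\le Ce^{-c\delta}. \tag{14}
$$

In a suitable direction of the cubic box, the points leave one empty slab of width at least $L/4$ and another of width at least $c\delta$. Inserting the vacuum projection in both makes the moments factorize, which proves the bound. It passes to infinite volume, and to the cylinder for times in $[0,L/8]$. For $n\le3$, the same proof allows one factor to be any fixed bounded local observable, with $C$ depending on that observable.

We now normalize and smooth the field. Define $\omega(k)$ and $g(k)$ by

$$
2R^2\Big(\cosh\frac\omega R-1\Big)=\mu^2+2R^2\sum_{i=1}^2\Big(1-\cos\frac{k_i}R\Big),\qquad g=\Big(2R\sinh\frac\omega R\Big)^{1/2}e^{-\omega/2}.
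$$

The function $g$ is analytic and $O(e^{-c|k|})$ in a complex strip of fixed width. Its kernel is therefore bounded by $Ce^{-c|x|}$. Let

$$
\xi=\hbar^{-1/2}g*(\eta-\langle\eta\rangle),
$$

with the convolution taken at fixed time. In infinite volume, the cumulants $\kappa_n$ of $\xi$ satisfy, for $n=2,3,4$,

$$
\kappa_n=\hbar^{n/2-1}\big[\kappa_n^{\rm tree}+O(R^{-2}e^{-c\delta})\big],\qquad|\kappa_n^{\rm tree}|\le Ce^{-c\delta}. \tag{15}
$$

The tree graphs have propagator $D_\mu$, vertices $-V_3$ and $-V_4$, and external lines $g*D_\mu$.

To prove Eq. (15), apply Sec. II B with $L$ of order $(\ln R)^2$. By Eqs. (6), (13), and (14), the graph expansion for $\eta$ holds in infinite volume, with a remainder that is both $O(R^{-N})$ and $O(e^{-c\delta})$. We take the geometric mean of these two bounds, with $N$ large.

A graph with $l$ loops carries an extra factor $\hbar^l$. Bound the $l$ lines outside a spanning tree by $CR$ each. The remaining internal lines are integrable with an exponential weight, and the external lines are bounded by $Ce^{-c|x|}$. Each loop thus costs $O(R^{-2})$, which proves Eq. (15).

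We need one refinement. Let $s_j(k)$ be the spatial Fourier transform of $\kappa_2$ at time separation $j$. Its tree value is $e^{-(j+1)\omega}$. The one-loop tadpoles only shift $\mu^2$ by $O(R^{-2})$. The one-loop bubble is $O(\hbar)$, because $\int D_\mu^2e^{c|x|}\le C$, and higher loops are $O(R^{-4})$. Hence, uniformly in $k$ and for $j=0,1,2$,

$$
s_j=zy^j+O(\hbar),\qquad z(k),\,y(k)=e^{-\omega(k)}+O(R^{-2}). \tag{16}
$$

### D. Finite-size analysis of the multi-magnon states

For a function $f_1$ on the time-zero plane and a symmetric function $f_2$ of two points, define

$$
B(f_1,f_2)=\Big\{\int f_1\xi+\frac1{\sqrt2}\iint f_2(x,y)\big[\xi(x)\xi(y)-\langle\xi(x)\xi(y)\rangle\big]\Big\}\Omega .
$$

By Eq. (15) and Schur's test, $B$ is uniformly bounded from $L^2\oplus L^2_{\rm sym}$ to $\Omega^\perp$. We write

$$
U=|\Omega\rangle\langle\Omega|+BB^*+W,\qquad G_j=B^*U^jB, \tag{17}
$$

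and use the same definitions on cylinders. For the free field of mass $\mu$, the operator $W$ is exactly the part of $U$ with three or more particles. For the interacting model we prove

$$
\|W\|\le e^{-\nu},\qquad\nu=\tfrac52\mu. \tag{18}
$$

Choose powers of two $t_0\in[(\ln R)^{1/2},2(\ln R)^{1/2})$ and $L_0\in[(\ln R)^2,2(\ln R)^2)$. We follow the sequence $(t,L)=2^n(t_0,L_0)$. Let $\tau(t,L)=\operatorname{Tr}W^t$ on the $L\times L$ cylinder. This is nonnegative, because $W$ is self-adjoint and $t$ is even. Expanding the power gives

$$
\tau(t,L)=X(t;L,L)+\sum\pm\operatorname{Tr}(G_{j_1}\cdots G_{j_r}), \tag{19}
$$

with fewer than $2^t$ terms, $r\le t$, and $j_i<t$.

The blocks of $G_j$ have kernels $\kappa_2$, $\kappa_3/\sqrt2$, and $(\kappa_2\kappa_2+\kappa_2\kappa_2+\kappa_4)/2$. Every cumulant here joins the left arguments to the right arguments. The sum in Eq. (19) thus consists of at most $C^t$ closed diagrams. **Each diagram has at most two connected components**, because every component passes through every junction between consecutive factors, and a junction contains at most two points.

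A connected diagram equals $L^2$ times a number independent of $L$, up to an error $R^{Ct}L^2e^{-cL}$. To see this, note that Eqs. (13) and (14) hold for the cumulants of $\xi$ with an extra factor $R^C$, the former for points of diameter at most $L/4$.

Consider first the configurations in which the spatial diameters of the cumulants sum to more than $L/8$. Half of their decay supplies $e^{-cL}$. The other half permits integration along a spanning tree, at a cost $R^{Ct}$. Every other configuration lifts uniquely to the plane once one point is fixed. Replacing its cumulants by their infinite-volume values, and then removing the restriction on the diameters, gives an error of the same form.

Since $t\ln R=o(L)$ uniformly along the sequence, the sum in Eq. (19) has the form

$$
a_tL^2+a'_tL^4+O(e^{-cL}),
$$

with the same coefficients for the sides $L/2$, $L$, and $2L$. Both powers of $L$ cancel in the combination

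$$
f(2L)-20f(L)+64f(L/2).
$$

By Eq. (12), this combination also cancels the first two terms of $X=Y+Y^2/2+O(Y^3)$, up to $O(e^{-cL})$. Dropping the nonnegative term $64\,\tau(t,L/2)$, we obtain

$$
\tau(t,2L)\le20\,\tau(t,L)+C(L/t)^6e^{-3\alpha t}+Ce^{-cL}\le20\,\tau(t,L)+\frac{e^{-\nu t}}{441}. \tag{20}
$$

The last step uses $3\alpha>\nu$, $t\ge(\ln R)^{1/2}$, and the fact that $L/t$ is of order $(\ln R)^{3/2}$. We also have $\tau(2t,2L)\le\tau(t,2L)^2$. Since $21^2=441$, the inequality

$$
\tau(t,L)\le e^{-\nu t}/441 \tag{21}
$$

propagates from $(t,L)$ to $(2t,2L)$.

To start the induction, compare Eq. (19) at $(t_0,L_0)$ with its free-field counterpart. The terms $X$ differ by $O(R^{-1/2})$, by Eq. (8) and the expression for $Y$ below Eq. (12). The kernels of $G_j$ are bounded and differ by $O(R^{-3/2})$, by Eqs. (13)–(15). The free value of $\tau$ is at most $\sum_{n\ge3}(\sum_ke^{-t_0\omega(k)})^n$. Therefore

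$$
\tau(t_0,L_0)\le CL_0^6e^{-3\mu t_0}+CR^{-1/2}+(CL_0^4)^{t_0}R^{-3/2}.
$$

Since $(CL_0^4)^{t_0}=R^{o(1)}$, the right side is $o(e^{-\nu t_0})$. Thus Eq. (21) holds along the whole sequence, and $\|W\|\le e^{-\nu}$ on each of these cylinders.

Finally, let $O$ be a bounded local observable, even if $h=0$. The components of $B^*O$ are second and third cumulants involving $O$. By Eqs. (13) and (14) and dominated convergence, $(O,WO)$ tends to its infinite-volume value. Such vectors are dense in $\mathcal H$, so Eq. (18) follows.

### E. The elementary gap $m_1$ and the threshold $2m_1$

We now work in infinite volume, on $\Omega^\perp$. For $|\lambda|>e^{-\nu}$ define

$$
F(\lambda)=B^*(\lambda-W)^{-1}B=\sum_{j\ge0}F_j\lambda^{-j-1},\qquad F_j=B^*W^jB.
$$

Equation (17) implies

$$
F_j=G_j-\sum_{i<j}F_iG_{j-1-i},\qquad(1-F)^{-1}=1+\sum_jG_j\lambda^{-j-1}, \tag{22}
$$

the second identity holding for large $\lambda$.

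At total momentum $P$, write $f_2=e^{iP(x+y)/2}f(r)$ with $r=x-y$. The operators then act on $\mathbb C\oplus L^2_{\rm even}(dr)$. They are norm continuous near $P=0$, by Eqs. (15), (18), and (22).

For real $\lambda>e^{-\nu}$, conjugate $\lambda-U=\lambda-W-BB^*$ by $(\lambda-W)^{-1/2}$. This gives the Birman–Schwinger principle at almost every $P$. The operators $\lambda-U$ and $1-F$ are invertible together, with comparable bounds, and their negative subspaces have equal dimensions.

By continuity in $P$, the energy $-R^{-1}\ln\lambda$ belongs to the zero-momentum spectrum exactly when $1-F(\lambda)$ is not invertible at $P=0$. For an isolated level, the dimension of the kernel is the number of energy bands through it. This is the meaning of degeneracy in the theorem.

We first prove that, at all $P$,

$$
\|F_j\|\le C\hbar\,e^{-\nu j}\qquad(j\ge2). \tag{23}
$$

By Eq. (18), it suffices to treat $F_2=G_2-G_1G_0-G_0G_1+G_0^3$. This operator is positive, so its norm is controlled by its diagonal blocks. Up to $O(\hbar)$, these blocks are obtained by replacing $G_j$ by $s_j(P)$ or by $s_j(P/2+k)s_j(P/2-k)$. For a sequence $zy^j$, the expression for $F_2$ equals $z(y-z)^2$. By Eq. (16), this is $O(R^{-4})$ in both blocks, which proves Eq. (23).

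From here on $P=0$. Equations (15) and (22) give the block form

$$
F_j=\begin{pmatrix}n_j&b_j^*\\ b_j&d_j(k)+K_j\end{pmatrix},\qquad\|wb_j\|\le C^{j+1}\hbar^{1/2},\quad\|wK_jw\|\le C^{j+1}\hbar,
$$

where $w=e^{c|r|}$. The multiplier $d_j$ is generated by the recursion (22) from the scalars $s_j(k)^2$. For $j\ge1$, it is $O(C^jR^{-2})$ in a complex strip. The operator $K_j$ is compact, so $\sup|d_j|\le\|F_j\|$ for real $k$. Thus Eq. (23) bounds each of $n_j$, $b_j$, $d_j$, and $K_j$.

The three-lines theorem combines the weighted and unweighted bounds:

$$
\|w^\theta K_jw^\theta\|\le(C^{j+1}\hbar)^\theta(C\hbar e^{-\nu j})^{1-\theta}\le C\hbar\,e^{-9\mu j/4}
$$

for a small fixed $\theta$. The same argument applies to $b_j$, and to $d_j$ in a narrower strip. We rename $w^\theta$ as $w$ and sum over $j$. For $|\lambda|\ge e^{-17\mu/8}$, the blocks of $F$ satisfy

$$
n=\frac{e^{-\mu}}\lambda+O(R^{-2}),\quad d=\frac{e^{-2\omega(k)}}\lambda+O(R^{-2}),\quad\|wb\|\le C\hbar^{1/2},\quad\|wKw\|\le C\hbar. \tag{24}
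$$

By analyticity, the first two estimates may be differentiated in $\lambda$ and $k$. We write $b^\dagger=\sum_jb_j^*\lambda^{-j-1}$.

For $|\lambda|\ge e^{-7\mu/4}$, the block $1-d-K$ is invertible. Its Schur complement is $1-e^{-\mu}/\lambda+O(R^{-2})$. By Rouché's theorem, this function has exactly one zero $\lambda_1$, which is simple and real. It gives the elementary gap:

$$
\lambda_1=e^{-Rm_1}=e^{-\mu}+O(R^{-2}). \tag{25}
$$

The upper-left entry of Eq. (22) now shows that $s_j(0)/\lambda_1^j$ tends to a nonzero constant. The scalar version of Eq. (22) reads

$$
\frac1{1-d(\lambda,k)}=1+\sum_js_j(k)^2\lambda^{-j-1}. \tag{26}
$$

At $k=0$, the right side diverges as $\lambda\downarrow\lambda_1^2$. Hence $d(\lambda_1^2,0)=1$ *exactly*. This identity allows us to resolve a binding energy far smaller than the error in Eq. (25).

Put $\lambda=\lambda_1^2e^E$ with $0<E\le\mu/2$. Since $d$ is even in $k$, Eq. (24) gives

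$$
1-d=(1+o(1))\Big(E+\frac{k^2}\mu\Big)+O\big((E+k^2)^2\big)\quad(|k|\le1), \tag{27}
$$

and $1-d\ge c\,(E+\min(k^2,1))$ for all $k$. For slightly negative $E$, the function $1-d$ has a zero. The remaining blocks are compact, so Weyl's theorem shows that the continuum begins at $2m_1$.

### F. The mass-gap ratio $m_2/m_1$

For $0<E\le\mu/2$ we have $1-n\le-c$. Eliminating the one-magnon block leaves the operator

$$
1-d-\hbar\mathcal V,\qquad\hbar\mathcal V=K+b(1-n)^{-1}b^\dagger,\qquad\|w\mathcal Vw\|\le C. \tag{28}
$$

We first compute the strength $\widehat{\mathcal V}(\lambda)=\iint\mathcal V(r,r')\,dr\,dr'$ at threshold. Let $\Gamma_j$ be the $\kappa_4$ part of $G_j$, and define $\widehat\Gamma_j$ by the same double integral. For large $\lambda$, the lower-right entry of Eq. (22), together with Eq. (26), gives

$$
\sum_j\widehat\Gamma_j\lambda^{-j-1}=\frac{\hbar\,\widehat{\mathcal V}(\lambda)}{[1-d(\lambda,0)]^2}+O(\hbar^2). \tag{29}
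$$

The left side is determined by the tree graphs in Eq. (15). At zero spatial momentum the propagator tends to $D(t)=e^{-\mu|t|}/(2\mu)$, and $g(0)^2\to2\mu e^{-\mu}$. With $e_j(t)=e^{-\mu|t|-\mu|j-t|}$, we find

$$
\begin{aligned}
\lim_{R\to\infty}\frac{\widehat\Gamma_j}\hbar=\frac{e^{-2\mu}}{8\mu^2}\Big\{&-V_4\int e_j(t)^2dt+2V_3^2\iint e_j(t)D(t-t')e_j(t')\,dt\,dt'\\
&+V_3^2\iint e^{-2\mu|t|}D(t-t')e^{-2\mu|j-t'|}\,dt\,dt'\Big\}.
\end{aligned}
$$

These are the contact, exchange, and annihilation graphs of Ref. [8]. Each integral is a linear combination of $je^{-2\mu j}$, $e^{-\mu j}$, $e^{-2\mu j}$, and $e^{-3\mu j}$. The coefficient of $je^{-2\mu j}$ in the braces is

$$
-V_4+\frac{2V_3^2}{\mu^2}+\frac{V_3^2}{\mu^2-4\mu^2}=A.
$$

Only this term produces a double pole at $\lambda=e^{-2\mu}$ in Eq. (29).

By Eq. (24), $\widehat{\mathcal V}$ is analytic and uniformly bounded, for large $R$, on compact subsets of the connected region $|\lambda|>e^{-17\mu/8}$, $\lambda\ne e^{-\mu}$. Vitali's theorem extends the convergence from large $\lambda$ to this region. Comparing the double poles yields

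$$
\widehat{\mathcal V}(\lambda)\to\frac A{8\mu^2}\qquad(R\to\infty,\ \lambda\to e^{-2\mu}). \tag{30}
$$

We now isolate the threshold singularity, as in Ref. [14]. Let $\rho=(1-d)^{-1}$, and let $u$ be the function $1/w(r)$. For $f=w^{-1}\psi$ we have $\hat f(0)=(u,\psi)$ and $|\hat f(k)-\hat f(0)|\le C|k|\,\|\psi\|$. Since $1/|k|$ is locally integrable in the plane, Eq. (27) gives, in operator norm,

$$
w^{-1}\rho\,w^{-1}=\mathcal L(E)\,|u\rangle\langle u|+O(1), \tag{31}
$$

where

$$
\mathcal L(E)=\int_{|k|\le1}\frac{d^2k}{(2\pi)^2}\,\rho=\Big(\frac\mu{4\pi}+o(1)\Big)\ln\frac1E+O(1).
$$

The errors are uniform in $E$.

The operator (28) is invertible exactly when $1-\hbar(w\mathcal Vw)(w^{-1}\rho w^{-1})$ is. The bounded part of Eq. (31) can be absorbed by a Neumann series. What remains has rank one, so a level occurs precisely when

$$
1=\hbar\,\mathcal L(E)\,\big[\widehat{\mathcal V}(\lambda)+O(\hbar)\big]. \tag{32}
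$$

The bracket is real, bounded, and continuous in $E$.

Any solution has $\mathcal L\ge c/\hbar$. Hence $E\to0$ as $R\to\infty$, and Eq. (30) applies. If $A<0$, there is no solution. If $A>0$, the right side is $O(\hbar)$ at $E=\mu/2$ and tends to $+\infty$ as $E\downarrow0$. A solution therefore exists, and every solution satisfies

$$
\ln\frac1E=(1+o(1))\,\frac{32\pi\mu}{\hbar A}. \tag{33}
$$

Last, we prove uniqueness. By Eq. (31), $\rho^{1/2}w^{-1}$ is uniformly bounded on $u^\perp$. The form of $\hbar\rho^{1/2}\mathcal V\rho^{1/2}$ is consequently $O(\hbar)$ on the orthogonal complement of $\rho^{1/2}w^{-1}u$. The operator (28) thus has at most one nonpositive eigenvalue, and $1-F$ has at most two, however small $E$ is.

On the other hand,

$$
-\partial_\lambda F=B^*(\lambda-W)^{-2}B\ge\frac F{\lambda+1},
$$

and this inequality holds at $P=0$ by continuity. As $\lambda$ decreases, an eigenvalue of $F$ that reaches one crosses it and stays above it. There are therefore at most two levels below the threshold, counted with multiplicity. One is $m_1$, so the solution of Eq. (32) is unique and nondegenerate.

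For this solution, $2-m_2/m_1=E/(Rm_1)$ and $Rm_1\to\mu$. Inserting $\hbar=\beta/R^3$ and Eq. (5) into Eq. (33) gives Eq. (3). This completes the proof of the theorem.

## III. SUMMARY AND DISCUSSIONS

We have determined the zero-momentum spectrum of the Ising model (1) up to the two-magnon threshold, for large $R$. In the broken-symmetry phase it consists of the vacuum, one magnon, and exactly one bound state, with

$$
\frac{m_2}{m_1}=2-\exp\Big[-\Big(\frac{48\pi\mu^3}{\beta^2(1-M^2)Q}+o(1)\Big)R^3\Big].
$$

No assumption about the particle content enters, since Eq. (18) controls all the remaining states.

At $h=0$ and $\beta\downarrow1$, we have $\mu^2\simeq2(\beta-1)$ and $Q\simeq24(\beta-1)$, so that $\gamma\simeq4\pi\mu$. The quartic coupling is $\hbar V_4\simeq2/R^3$. The exponent $\gamma R^3$ is then $8\pi$ times the ratio of the mass to the coupling, as predicted in Ref. [8]. Away from $\beta=1$, Eq. (3) contains the full temperature dependence.

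Caselle *et al.* proposed an unbinding line in the temperature-field plane, and their simulations suggested that it coincides with the critical isotherm [20]. In the present limit, the line is $Q=0$, that is,

$$
\beta=\frac{3(1-3M^2)}{(1-M^2)(3+M^2)},\qquad h=\operatorname{artanh}M-\beta M,\qquad0<M<\frac1{\sqrt3}.
$$

Near the critical point it becomes $1-\beta\simeq\frac73(3h/8)^{2/3}$. This is also where the tree kernel of Ref. [8] vanishes when it is continued above the critical temperature. The line lies strictly on the high-temperature side, and the bound state survives at $\beta=1$ for every fixed $h>0$. This agrees qualitatively with the recent calculations on the critical isotherm [6,7].

The required size of $R$ is not explicit, and it depends on $(\beta,h)$. The universal ratio near $1.83$ belongs to the opposite order of limits, in which the critical point is approached at fixed $R$. The dimensionless coupling, of order $1/(\mu R^3)$ here, is then no longer small. A proof of binding in that regime remains open.

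## References

[1] A. B. Zamolodchikov, Int. J. Mod. Phys. A **4**, 4235 (1989).

[2] M. Caselle, M. Hasenbusch, and P. Provero, Nucl. Phys. B **556**, 575 (1999).

[3] Y. Nishiyama, Phys. Rev. E **77**, 051112 (2008); arXiv:0804.1586.

[4] Y. Nishiyama, Physica A **413**, 577 (2014).

[5] F. Rose, F. Benitez, F. Léonard, and B. Delamotte, Phys. Rev. D **93**, 125018 (2016).

[6] J. Taylor, M. Yusuf, and Z. Papić, arXiv:2608.07655.

[7] G. Fardelli, A. L. Fitzpatrick, E. Katz, and Y. Xin, arXiv:2609.10670.

[8] M. Caselle, M. Hasenbusch, P. Provero, and K. Zarembo, Phys. Rev. D **62**, 017901 (2000); Nucl. Phys. B **623**, 474 (2002).

[9] R. S. Schor, Commun. Math. Phys. **59**, 213 (1978); **92**, 369 (1984); M. O'Carroll, J. Math. Phys. **26**, 2342 (1985).

[10] R. S. Schor and M. O'Carroll, J. Stat. Phys. **99**, 1207 (2000); **99**, 1265 (2000).

[11] T. Spencer, Commun. Math. Phys. **44**, 143 (1975); J. Dimock and J.-P. Eckmann, Commun. Math. Phys. **51**, 41 (1976); Ann. Phys. (N.Y.) **103**, 289 (1977); H. Koch, Ann. Inst. H. Poincaré A **31**, 173 (1979).

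[12] OpenAI, *The periodic spin-one Haldane gap*, preprint (2026), github.com/openai/math.

[13] T. Grover, arXiv:2611.07400.

[14] B. Simon, Ann. Phys. (N.Y.) **97**, 279 (1976).

[15] *An upper gap for the near-critical planar Ising model*, arXiv:2612.28882.

[16] M. Kac and E. Helfand, J. Math. Phys. **4**, 1078 (1963).

[17] D. Ruelle, Ann. Phys. (N.Y.) **69**, 364 (1972); J. L. Lebowitz and A. Martin-Löf, Commun. Math. Phys. **25**, 276 (1972).

[18] A. Raoufi, Ann. Probab. **48**, 760 (2020).

[19] J. Fröhlich, B. Simon, and T. Spencer, Commun. Math. Phys. **50**, 79 (1976).

[20] M. Caselle, M. Hasenbusch, P. Provero, and K. Zarembo, Nucl. Phys. B Proc. Suppl. **106**, 504 (2002).
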